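\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\ddc}{dd^{c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fM}{\mathfrak M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
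\newcommand{\Kthree}{\Lambda_{\mathrm{K3}}}

\title{Diameters of Hyperk\"ahler Metrics and Rigid Isotropic Nef Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the diameter of every Ricci-flat K\"ahler metric on a compact hyperk\"ahler manifold from its period, up to a factor that depends only on the deformation type. At unit volume the squared diameter is comparable to $1/(x_1x_2x_3^{\pm1})$. Here $x_1,x_2,x_3$ are the first successive minima of $H^2(X,\Z)$ in the Hodge norm, truncated at $1$, and the sign depends only on the cusp of the moduli space.

We deduce a classification of rigid isotropic nef classes in all dimensions. Such a class contains more than one closed positive current exactly when it lies in a rational isotropic subspace of dimension at most two, or in one of dimension three and sign $+1$. In particular, every irrational isotropic nef $\R$-divisor class is rigid. This answers questions of Sibony--Soldatenkov--Verbitsky and Fu--Ouyang.
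\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a Calabi--Yau manifold, by which we mean a compact connected K\"ahler manifold with trivial canonical bundle. Each K\"ahler class $\beta$ carries one Ricci-flat K\"ahler metric \cite{Yau}, and we write $D(\beta)$ for its diameter. The volume of this metric is an intersection number. No such expression is available for the diameter, although it decides whether a family of these metrics collapses, and at which scale.

On the side of pluripotential theory, a nef class is \emph{rigid} if it contains only one closed positive $(1,1)$-current. Rigid classes first arose from automorphisms \cite{Cantat,DS}. Filip--Tosatti \cite{FT} proved rigidity for irrational isotropic nef divisor classes on projective K3 surfaces of Picard rank at least three without $(-2)$-curves. Sibony--Soldatenkov--Verbitsky \cite{SSV} treated hyperk\"ahler manifolds with $b_2\ge7$, for isotropic classes orthogonal to no nonzero rational class and in some further cases. They asked what happens for the remaining irrational classes. Fu--Ouyang \cite{FO} found a nonrigid irrational class on a Kummer surface, disproving a conjecture of Tosatti \cite{Tosatti}, and asked for a classification.

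On the metric side, collapsed limits of K3 surfaces were classified by Sun--Zhang \cite{SZ}. Ouyang--Tian \cite{OT} identified the limits of unit diameter in terms of periods, as conjectured by Odaka--Oshima \cite{OO}. With this four-dimensional theory, Fu--Ouyang showed that an isotropic nef class on a K3 surface is rigid precisely when the nearby metrics shrink to a point. In higher dimensions, Li--Tosatti \cite{LT} found the order of the diameter along polarized one-parameter degenerations.

In this paper $X$ is a compact hyperk\"ahler manifold: it is simply connected, of complex dimension $2n$, and $H^{2,0}(X)$ is spanned by a symplectic form $\sigma$. Let $q$ be the Beauville--Bogomolov--Fujiki form on $\Lambda=H^2(X,\Z)$. A K\"ahler class $\beta$ determines the positive three-plane
\[
P=P(X,\beta)=\langle\operatorname{Re}\sigma,\operatorname{Im}\sigma,\beta\rangle\subset\Lambda_\R
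\]
and the Hodge norm $\|v\|_P^2=q(v_P)-q(v_{P^\perp})$. Let $\lambda_1\le\lambda_2\le\cdots$ be the successive minima of $\Lambda$ in this norm, and put
\[
x_i=x_i(P)=\min(\lambda_i,1),\qquad i=1,2,3.
\]
Call a subspace \emph{isotropic} if $q$ vanishes identically on it. Since $|q(v,w)|\le\|v\|_P\|w\|_P$, the lattice vectors of norm less than $1$ span an isotropic subspace $W(P)\subset\Lambda_\Q$. Its dimension is at most three.

The first theorem computes the diameter from these data.

\begin{theorem}\label{thm:diameter}
Fix a deformation type of compact hyperk\"ahler manifolds. There are a constant $C$, and a monodromy invariant sign $\eps(W)\in\{+1,-1\}$ for each three-dimensional isotropic subspace $W\subset\Lambda_\Q$, such that for every $X$ of this type and every K\"ahler class $\beta$ on $X$,
\[
\frac{C^{-1}}{x_1x_2x_3^{\eps}}\ \le\ \frac{D(\beta)^2}{\sqrt{q(\beta)}}\ \le\ \frac{C}{x_1x_2x_3^{\eps}}.
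\]
Here $\eps=\eps(W(P))$ if $\dim W(P)=3$. Otherwise $x_3=1$ and the sign plays no role.
\end{theorem}

The middle term is a fixed multiple of the squared diameter at unit volume. The estimate is uniform over the whole moduli space, with no assumption on projectivity, on $b_2$, or on the walls of the K\"ahler cone. The subspaces $W$ form finitely many monodromy orbits, so only finitely many signs are involved.

The second theorem is the classification of rigid classes. For $\alpha\in\Lambda_\R$, let $V_\alpha\subset\Lambda_\Q$ be the smallest subspace whose real span contains $\alpha$.

\begin{theorem}\label{thm:rigid}
Let $\alpha\ne0$ be a nef class with $q(\alpha)=0$ on a compact hyperk\"ahler manifold. Then $\alpha$ is nonrigid if and only if $V_\alpha$ is isotropic and one of the following holds:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\dim V_\alpha\le2$;
\item $\dim V_\alpha=3$ and $\eps(V_\alpha)=+1$.
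\end{enumerate}
For any K\"ahler class $\kappa$, the diameter $D(\alpha+t\kappa)$ stays between two positive constants as $t\to0^+$ if $\alpha$ is nonrigid, and tends to zero if $\alpha$ is rigid.
\end{theorem}

For divisor classes the signs disappear, and the hypotheses in the rigidity criteria of \cite{FT,SSV} and \cite[Theorem 1.5]{FO} are not needed.

\begin{corollary}\label{cor:algebraic}
On a compact hyperk\"ahler manifold $X$, at most countably many isotropic nef rays are nonrigid. If $X$ is projective, then every irrational isotropic nef class in $\NS(X)_\R$ is rigid. Moreover, for all ample $\beta\in\NS(X)_\R$,
\[
D(\beta)^2\asymp\sqrt{q(\beta)}+\sup_{\substack{0\ne e\in\NS(X)\\ q(e)=0}}\frac{q(\beta)}{|q(e,\beta)|},
\]
with constants depending only on $X$. An empty supremum is zero.
\end{corollary}

Both signs occur, and they can be computed. Below, $W^\perp/W$ stands for the negative definite lattice $(W^\perp\cap\Lambda)/(W\cap\Lambda)$.

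\begin{theorem}\label{thm:signs}
\begin{enumerate}[label=\textup{(\alph*)}]
\item For K3 surfaces, $\eps(W)=+1$ if $W^\perp/W\cong E_8(-1)^{\oplus2}$, and $\eps(W)=-1$ if $W^\perp/W\cong D_{16}^+(-1)$. These subspaces keep their signs in the lattice of $K3^{[n]}$-type.
\item For $K3^{[2]}$-type, $\eps(W)=+1$ if the root system of $W^\perp/W$ is $2E_8+A_1$ or $E_7+D_{10}$. In the remaining two cases, $D_{16}+A_1$ and $A_{17}$, one has $\eps(W)=-1$.
\item Every manifold of $K3^{[n]}$-type with trivial Picard group carries an irrational nonrigid isotropic nef class.
\end{enumerate}
\end{theorem}

For any deformation type, Corollary~\ref{cor:criterion} reads off the sign from one algebraic degeneration. For $K3^{[n]}$-type, Proposition~\ref{prop:hilb} reduces this to a degeneration of polarized K3 surfaces. We do not list the signs for the other known types.

The proof uses no structure theory of collapsing. We first show that $D(\beta)^2$ is comparable to the size of the set of positive currents in $\beta$; one of the two inequalities is due to Fu--Ouyang. That size is monotone in $\beta$. Combined with hyperk\"ahler rotation, monotonicity shows that $x_1x_2x_3D^2/\sqrt q$ decreases, up to a constant, as one moves into a cusp. It is therefore enough to estimate the diameter along a few rays, and we realize these rays by algebraic degenerations.

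The exact exponent in the case $\eps=-1$ uses the hyperk\"ahler SYZ theorem, recently proved in \cite{OpenAI} and \cite{EM}. Theorem~\ref{thm:rigid} does not depend on it, see Remark~\ref{rem:syz}.

\section*{Declaration of AI use}
This paper was written by an AI system, starting from the paper of Fu and Ouyang \cite{FO}.

\section{Background and conventions}\label{sec:background}

We write $a\lesssim b$ for $a\le Cb$ with a uniform constant, and $a\asymp b$ if also $b\lesssim a$.

\subsection{Hyperk\"ahler manifolds: periods, cones, and fibrations}

Fix a connected component $\fM$ of the moduli space of marked hyperk\"ahler manifolds of the given type. The lattice $\Lambda$ has signature $(3,b_2-3)$, and $\int\beta^{2n}$ is a fixed positive multiple of $q(\beta)^n$. The monodromy group $\Gamma\subset O(\Lambda)$ is the stabilizer of $\fM$. The period of $X\in\fM$ is the oriented two-plane $H(X)=\langle\operatorname{Re}\sigma,\operatorname{Im}\sigma\rangle$.

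\begin{theorem}[\cite{Huybrechts,Boucksom,Verbitsky,Markman}]\label{thm:torelli}
\begin{enumerate}
\item The period map is a local isomorphism from $\fM$ onto the space of oriented positive two-planes. If $H^\perp\cap\Lambda=0$, then exactly one member of $\fM$ has period $H$.
\item The group $\Gamma$ has finite index in $O(\Lambda)$.
\item A class in the positive cone is K\"ahler if and only if it is positive on all curves. In particular, the K\"ahler cone is the whole positive cone if $\Pic X=0$, or if $\Pic X=\Z e$ with $q(e)\ge0$.
\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{OpenAI,EM,Matsushita}]\label{thm:syz}
Let $e\ne0$ be an integral nef class with $q(e)=0$. Then a multiple $A$ of $e$ is globally generated. It remains so, with constant $h^0$, on all small deformations on which $e$ has type $(1,1)$.
\end{theorem}

The first assertion is the SYZ theorem, and the second is due to Matsushita.

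\subsection{Positive three-planes and reduction theory}

Let $\cG$ be the space of positive three-planes in $\Lambda_\R$. Any $P'\in\cG$ is the graph of a linear map $P\to P^\perp$. Write the singular values of this map as $\tanh r_i$. Then $P$ has an orthonormal basis $u_i$, and $P'$ has an orthonormal basis
\begin{equation}\label{eq:cartan}
u_i'=(\cosh r_i)u_i+(\sinh r_i)w_i,\qquad i=1,2,3,
\end{equation}
where the $w_i\in P^\perp$ with $r_i>0$ are orthonormal for $-q$. Put
\[
\rho(P,P')=r_1+r_2+r_3.
\]
This is a continuous symmetric function, invariant under $O(\Lambda_\R)$. The maximum of $\|v\|_{P'}/\|v\|_P$ is $e^{\max r_i}$.

Let $r\le3$ be the largest dimension of an isotropic subspace of $\Lambda_\Q$. A \emph{frame} consists of $r$ mutually orthogonal pairs of isotropic vectors $e_i,f_i\in\Lambda_\Q$ with $q(e_i,f_i)=1$, and a positive $(3-r)$-plane $P_0$ orthogonal to them. For $y\in(0,1]^r$ set
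\[
P(y)=P_0\oplus\bigoplus_{i=1}^r\R\,(y_i^{-1}e_i+y_if_i),
\]
and put $y_i=1$ for $i>r$. In the norm of $P(y)$ the vectors $e_i,f_i$ are orthogonal, of lengths $y_i$ and $y_i^{-1}$. The norm on their orthogonal complement does not depend on $y$.

\begin{lemma}\label{lem:reduction}
\begin{enumerate}[label=\textup{(\alph*)}]
\item For a fixed frame, $\rho(P(y),P(y'))=\sum_i|\log(y_i/y_i')|$. If $y_1\le\dots\le y_r$, then $x_i(P(y))\asymp y_i$.
\item There are finitely many frames and a constant $R$ such that every $P\in\cG$ satisfies $\rho(\gamma P,P(y))\le R$ for some $\gamma\in\Gamma$, one of these frames, and some $y_1\le\dots\le y_r\le1$.
\item Let $W=\langle e_1,\dots,e_j\rangle$. Suppose that planes $P_s$ satisfy, as $s\to0$ and for each fixed $v$,
\[
\|v\|_{P_s}\lesssim s\ \ (v\in W),\qquad \|v\|_{P_s}\lesssim1\ \ (v\in W^\perp),\qquad \|v\|_{P_s}\lesssim s^{-1}\ \ (v\in\Lambda_\R).
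\]
Then $\rho(P_s,P(s,\dots,s,1,\dots,1))$ is bounded, where $s$ is repeated $j$ times.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the definitions, since $\Lambda$ is commensurable with a lattice adapted to the frame.

Part (b) is Borel's reduction theory \cite[\S\S12--15]{Borel69} for the arithmetic group $\Gamma$. Finitely many rational translates of a Siegel set cover $\cG$ modulo $\Gamma$, and a Siegel set stays at bounded distance from an orbit of a maximal $\Q$-split torus. After permuting the pairs and exchanging $e_i$ with $f_i$ where necessary, the points of these orbits are the stated planes $P(y)$.

For (c), the norm of $P(s,\dots,s,1,\dots,1)$ has an orthonormal basis made of the $e_i/s$ and $sf_i$ with $i\le j$, and of fixed vectors of $W^\perp_\R$. All of these are bounded in the norm of $P_s$.
\end{proof}

\section{A flat torus model}\label{sec:torus}

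The two signs can already be seen on a four-torus. Give $\R^4/\Z^4$ the metric $\sum\ell_i^2\,d\theta_i^2$ with $\prod\ell_i=1$. Its period is the plane of self-dual classes, and $d\theta_i\wedge d\theta_j$ has norm $(\ell_i\ell_j)^{-1}$. Consider the isotropic subspaces
\[
W_+=d\theta_1\wedge H^1,\qquad W_-=\textstyle\bigwedge^2\langle d\theta_1,d\theta_2,d\theta_3\rangle.
\]
If $\ell=(s^{-3/2},s^{1/2},s^{1/2},s^{1/2})$, the three generators of $W_+$ have norm $s$, and the squared diameter is comparable to $s^{-3}$. If $\ell=(s^{-1/2},s^{-1/2},s^{-1/2},s^{3/2})$, the three generators of $W_-$ have norm $s$, and the squared diameter is comparable to $s^{-1}$.

These are the two formulas of Theorem~\ref{thm:diameter} at $x_1=x_2=x_3=s$. The successive minima agree in the two families, so they alone cannot determine the diameter.

\section{Positive currents measure the diameter}\label{sec:currents}

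In this section $X$ is any Calabi--Yau manifold, of complex dimension $N$. All its Ricci-flat K\"ahler metrics have the same normalized volume measure $\mu$. Following \cite{SSV}, for a nef class $\beta$ we put
\[
d(\beta)=\sup\Big\{\int_X|u|\,d\mu:\ \ddc u=T-T',\ \int_Xu\,d\mu=0\Big\},
\]
where $T,T'$ range over the closed positive currents in $\beta$. Thus $d$ is homogeneous of degree one, and $\beta$ is rigid if and only if $d(\beta)=0$.

\begin{lemma}\label{lem:monotone}
If $\beta$ and $\beta'-\beta$ are nef, then $d(\beta)\le d(\beta')$. The function $d$ is upper semicontinuous. In particular, $d(\alpha+t\kappa)\to d(\alpha)$ as $t\to0^+$ for $\alpha$ nef and $\kappa$ K\"ahler.
\end{lemma}

\begin{proof}
For the first claim, add one positive current in $\beta'-\beta$ to both $T$ and $T'$. The second follows from the $L^1$ compactness of normalized quasi-plurisubharmonic functions, see \cite[\S3]{SSV}. The third follows from the first two.
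\end{proof}

The upper bound in the next proposition is the argument of \cite[Proposition 4.1]{FO}. For the lower bound we test a Monge--Amp\`ere equation against a distance function. Related uses of Stokes' theorem and Cauchy--Schwarz appear in \cite{Berman,GGZ}.

\begin{proposition}\label{prop:dD}
For every K\"ahler class $\beta$ one has $d(\beta)\asymp D(\beta)^2$, with constants depending only on $N$.
\end{proposition}

\begin{proof}
Let $\omega\in\beta$ be Ricci-flat and put $D=D(\beta)$. The Green function of $\omega$, taken with respect to $\mu$, has mean zero and is bounded below by $-C_ND^2$ \cite[Theorem 3.2]{BM}. Its $L^1(\mu)$ norm in each variable is therefore at most $2C_ND^2$. If $\ddc u=T-T'$ as above, the measure $(\Delta_\omega u)\mu$ has total variation bounded in terms of $N$. Green's formula gives $\int|u|\,d\mu\lesssim D^2$.

Conversely, take two points at distance $D$. By Bishop--Gromov, the balls of radius $D/4$ around them have measure at least $4^{-2N}$. Smoothing the distance from one of them and subtracting the mean, we obtain a smooth function $f$ with
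\[
\int f\,d\mu=0,\qquad |df|_\omega\le2,\qquad |f|\le2D,\qquad \int f^2\,d\mu\gtrsim D^2.
\]
By Yau's theorem there is a K\"ahler form $\omega_u=\omega+\ddc u$ with
\[
\omega_u^N=\Big(1+\frac f{4D}\Big)\omega^N,\qquad \int u\,d\mu=0.
\]
Put $\Theta=(\int\omega^N)^{-1}\sum_{j=0}^{N-1}\omega^j\wedge\omega_u^{N-1-j}$. This form is closed and positive, $\int\omega\wedge\Theta=N$, and $\ddc u\wedge\Theta=\frac f{4D}\mu$. Hence
\[
I:=\int du\wedge d^cu\wedge\Theta=-\int\frac{uf}{4D}\,d\mu\le\frac12\int|u|\,d\mu\le d(\beta).
\]
Since $df\wedge d^cf\lesssim\omega$, Cauchy--Schwarz gives
\[
D\lesssim\int\frac{f^2}{4D}\,d\mu=-\int df\wedge d^cu\wedge\Theta\le I^{1/2}\Big(\int df\wedge d^cf\wedge\Theta\Big)^{1/2}\lesssim d(\beta)^{1/2}.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:collapse}
Let $\alpha$ be nef and $\kappa$ K\"ahler. If $\alpha$ is rigid, then $D(\alpha+t\kappa)\to0$ as $t\to0^+$. Otherwise $D(\alpha+t\kappa)\asymp1$.
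\end{corollary}

\begin{proof}
Combine Lemma~\ref{lem:monotone} and Proposition~\ref{prop:dD}.
\end{proof}

\section{Comparison of diameters along the period space}\label{sec:comparison}

We return to hyperk\"ahler manifolds. Monotonicity compares K\"ahler classes on one complex manifold. Hyperk\"ahler rotation turns it into a comparison between arbitrary periods.

\begin{proposition}\label{prop:lipschitz}
There is a $\Gamma$-invariant function $F:\cG\to(0,\infty)$ such that, with constants depending only on $n$,
\begin{enumerate}[label=\textup{(\roman*)}]
\item $D(\beta)^2/\sqrt{q(\beta)}\asymp F(P(X,\beta))$ for every $X\in\fM$ and every K\"ahler class $\beta$;
\item $F(P')\lesssim e^{\rho(P,P')}F(P)$ for all $P,P'\in\cG$.
\end{enumerate}
\end{proposition}

\begin{proof}
Call a subspace of $\Lambda_\R$, or a vector, \emph{generic} if it is orthogonal to no nonzero element of $\Lambda$. In a generic subspace, all vectors outside countably many proper subspaces are generic.

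\emph{Step 1: generic planes.} Let $P\in\cG$ be generic, and choose a generic oriented two-plane $H\subset P$. By Theorem~\ref{thm:torelli} there is a unique $X_H\in\fM$ with period $H$, and $P\cap H^\perp$ contains a unique K\"ahler class $\beta$ with $q(\beta)=1$. Conversely, any metric with period $P$ and $q=1$ has a parallel complex structure with period $H$, so it is isometric to the Ricci-flat metric of $(X_H,\beta)$. Thus $F_0(P):=D(\beta)^2$ is well defined and $\Gamma$-invariant.

Suppose that $P'$ also contains $H$, and let $\beta'$ be the corresponding class on $X_H$. Then $q(\beta,\beta')=\cosh\rho$, where $\rho=\rho(P,P')$. The class $e^\rho\beta-\beta'$ has square zero and pairs nonnegatively with $\beta$. It lies in the closure of the positive cone, so it is nef. Lemma~\ref{lem:monotone} and Proposition~\ref{prop:dD} give
\begin{equation}\label{eq:onestep}
F_0(P')\lesssim e^{\rho(P,P')}F_0(P).
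\end{equation}

\emph{Step 2: chains of three moves.} Let $P,P'$ be any generic planes, with bases as in \eqref{eq:cartan}. Choose generic vectors $v_i\in P$ close to $u_i$ and $v_i'\in P'$ close to $u_i'$. In the chain
\[
P=\langle v_1,v_2,v_3\rangle,\quad\langle v_1',v_2,v_3\rangle,\quad\langle v_1',v_2',v_3\rangle,\quad\langle v_1',v_2',v_3'\rangle=P',
\]
all planes are positive, and consecutive ones share a generic two-plane. The values of $\rho$ on consecutive pairs are as close as we like to $r_1,r_2,r_3$. Three applications of \eqref{eq:onestep} prove \eqref{eq:onestep} for $P$ and $P'$.

\emph{Step 3: all planes.} Define $F(P)$ as the upper limit of $F_0$ over generic planes tending to $P$. By Step~2 and the continuity of $\rho$, the function $F$ is finite and positive and satisfies (ii). Moreover, every limit of $F_0$ at $P$ is comparable to $F(P)$. By the local Torelli theorem and the implicit function theorem, each Ricci-flat K\"ahler metric on a member of $\fM$ is a smooth limit of such metrics with generic periods. This gives (i).
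\end{proof}

\section{Degenerations produce a dichotomy}\label{sec:degenerations}

\subsection{Essential valuations and monomial charts}\label{subsec:charts}

Let $\cX\to\cC$ be a projective morphism from a smooth variety to a smooth algebraic curve, and let $\tau$ be a local parameter at $0\in\cC$. Assume that $X_\tau$ is a Calabi--Yau manifold of dimension $N$ for small $\tau\ne0$, and that $X_0$ is reduced with simple normal crossings. Let $L$ be a line bundle which is ample on these $X_\tau$, and put $m=\big|\log|\tau|\big|$.

Scale a relative holomorphic volume form $\Omega$ so that it extends over $X_0$ and does not vanish on all of $X_0$. The components on which it does not vanish are called essential. Let $k+1$ be the largest number of essential components with a common point. Then $k$ is the dimension of the essential skeleton, and
\begin{equation}\label{eq:volume}
\int_{X_\tau}|\Omega_\tau|^2\asymp m^k,
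\end{equation}
see \cite{BJ} or \cite[\S2]{LT}.

\begin{theorem}[Li--Tosatti {\cite[Theorem 1.1]{LT}}]\label{thm:LT}
If $k\ge1$, then $D(X_\tau,L)^2\asymp m$.
\end{theorem}

Let $Y$ be a component of an intersection of $k+1$ essential components. Near a general point of $Y$, choose rational functions $z_0,\dots,z_k,\zeta_1,\dots,\zeta_{N-k}$ which are local coordinates and satisfy $\tau=z_0\cdots z_k$. In these coordinates $\Omega_\tau$ is a unit times $\bigwedge_{i\ge1}d\log z_i\wedge\bigwedge_j d\zeta_j$.

Fix positive, $\Q$-linearly independent weights $w_0,\dots,w_k$ with sum $1$. The formula
\[
\nu\Big(\sum_ac_a(\zeta)z^a\Big)=\min\{w\cdot a:c_a\ne0\}
\]
defines a valuation on $\C(\cX)$, of rational rank $k+1$ and with residue field $\C(Y)$. We call $\nu$ an \emph{essential valuation}. These are exactly the points of rational rank $k+1$ in the essential skeleton \cite{MN}.

Each nonzero rational function has a unique leading monomial for $\nu$. Hence, given finitely many such functions $g$, there are $\eta>0$ and a polydisc $\Delta$ around a general point of $Y$ such that on
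\[
U_\tau=\Big\{\Big|\frac{\log|z_i|}{\log|\tau|}-w_i\Big|<\eta\ \ (1\le i\le k),\ \ \zeta\in\Delta\Big\}\subset X_\tau
\]
each of them satisfies, uniformly as $\tau\to0$,
\begin{equation}\label{eq:leading}
g=c(\zeta)\,z^a\,(1+o(1)),\qquad \nu(g)=w\cdot a.
\end{equation}
Here $a\in\Z^{k+1}$ and $|c|\asymp1$. In the coordinates $\log z_i$ and $\zeta$, the set $U_\tau$ is a product of $\Delta$ with $k$ flat cylinders of length comparable to $m$. By \eqref{eq:volume}, the restriction of $\mu$ to $U_\tau$ is uniformly comparable to the flat probability measure on this product.

\subsection{Collapse of the fibers of a semiample class}

Let $A$ be a second line bundle, globally generated on $X_\tau$ for small $\tau\ne0$. Let $K\subset\C(\cX)$ be the field generated over $\C(\cC)$ by ratios of sections of $A$ on the generic fiber. The next proposition shows that there is no intermediate growth rate. The last step of its proof, from a set of definite volume to a diameter bound, follows \cite[\S4]{LT}, which builds on \cite{DPS}.

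\begin{proposition}\label{prop:dichotomy}
Let $\nu$ be an essential valuation, and put $\beta_\tau=A+L/m$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\nu(K^*)\not\subset\Q$, then $D(X_\tau,\beta_\tau)^2\gtrsim m$.
\item If $\nu(K^*)\subset\Q$, then $D(X_\tau,\beta_\tau)\lesssim1$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Take $g\in K$ with $\nu(g)\notin\Q$. Its exponent $a$ in \eqref{eq:leading} is not a multiple of $(1,\dots,1)$. So on $U_\tau$ the function $m^{-1}\log|g|$ is, up to $o(1)$, a fixed nonconstant affine function of the variables $\log|z_i|/\log|\tau|$ with $i\ge1$. It follows that
\[
\int_{X_\tau}\big|\log|g|-c\,\big|\,d\mu\gtrsim m
\]
uniformly in $c\in\R$. Now $g$ is a ratio of two sections of a fixed multiple of $A$, so $d(X_\tau,A)\gtrsim m$. Lemma~\ref{lem:monotone} and Proposition~\ref{prop:dD} prove (a).

(b) Let $B_\tau$ be the image of $X_\tau$ under $|A|$ and put $p=\dim B_\tau$. Then $\C(\cX)$ has transcendence degree $N-p$ over $K$. Let $\overline K$ be the residue field of $\nu|_K$. The value group of $K$ has rank one, so Abhyankar's inequality for the extension $K\subset\C(\cX)$ reads
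\[
(N-k-\trdeg_\C\overline K)+k\le N-p.
\]
Hence there are $g_1,\dots,g_p\in K$ of value zero whose residues $c_1,\dots,c_p\in\C(Y)$ are algebraically independent.

\emph{A product box.} After renumbering, $c_1,\dots,c_p,\zeta_{p+1},\dots,\zeta_{N-k}$ are coordinates at a general point of $Y$. By \eqref{eq:leading}, $g_j=c_j(\zeta)+o(1)$ on $U_\tau$. Apply the inverse function theorem in $\zeta$ for each fixed $z$. It shows that the rational map
\[
(z_1,\dots,z_k,\ g_1,\dots,g_p,\ \zeta_{p+1},\dots,\zeta_{N-k})
\]
identifies an open subset $Q_\tau\subset U_\tau$ with a product of the $k$ cylinders and $N-k$ fixed squares. On $Q_\tau$ the measure $\mu$ is again comparable to the flat probability measure.

\emph{Areas of slices.} A \emph{slice} of $Q_\tau$ is obtained by fixing all coordinates but one. Embed $X_\tau$ by a fixed multiple of $L$. Each coordinate is then a ratio of forms of bounded degree. Almost every slice is therefore an open subset of an irreducible component $Z$ of the intersection of $X_\tau$ with $N-1$ hypersurfaces of bounded degree. B\'ezout's theorem gives $L\cdot Z\lesssim1$, and so also $A\cdot Z\lesssim1$.

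The functions $g_1,\dots,g_p$ come from $B_\tau$, and they define a generically finite map on it. So almost every slice on which they are all constant is contracted in $B_\tau$, and has $A\cdot Z=0$. This includes the cylindrical slices. For the Ricci-flat metric in $\beta_\tau$, we conclude that almost every cylindrical slice has area $\lesssim1/m$, and almost every square slice has area $\lesssim1$.

\emph{Distances.} Consider a conformal metric of area $a$ on a flat cylinder of circumference $2\pi$ and length $\ell\ge1$. Join two points by a segment of a generator followed by a circular arc. By Cauchy--Schwarz, the mean distance between two points, taken with respect to the flat probability measure, is $\lesssim\sqrt{\ell a}$. On a square the same argument gives $\lesssim\sqrt a$. Thus the mean distance within almost every slice is $\lesssim1$.

Changing one coordinate at a time, we find that the mean distance between two points of $Q_\tau$ is $\lesssim1$. Hence some ball $B(o,R)$ has measure at least $c$, with $R$ and $c>0$ independent of $\tau$. Choose $o'$ at distance $\ell\ge D(\beta_\tau)/2$ from $o$. If $\ell>R$, then $B(o,R)$ lies in $B(o',\ell+R)\setminus B(o',\ell-R)$, and Bishop--Gromov gives
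\[
c\le1-\Big(\frac{\ell-R}{\ell+R}\Big)^{2N}\le\frac{4NR}{\ell}.
\]
So $\ell$ is bounded.
\end{proof}

\subsection{Hyperk\"ahler families that approach a given cusp}

\begin{lemma}\label{lem:family}
Let $X\in\fM$ have an ample class $L$, and let $A$ be zero or a class as in Theorem~\ref{thm:syz}. Let $M\subset\Lambda_\Q$ be the span of $L$ and $A$, and let $W'\subset M^\perp$ be isotropic of dimension $j\in\{1,2\}$.

After replacing $L$ by a multiple, there is a family as in Subsection~\ref{subsec:charts}, with $k\ge1$, on whose fibers $L$ is ample and $A$ is globally generated. For small $\tau>0$ the fibers carry continuous markings in $\fM$, and with $s=m^{-1/j}$ the Hodge norms on $M^\perp$ satisfy
\begin{equation}\label{eq:schmid}
\|v\|\lesssim s\ \ (v\in W'),\qquad\|v\|\lesssim1\ \ (v\in W'^\perp\cap M^\perp),\qquad\|v\|\lesssim s^{-1}\ \ (v\in M^\perp).
\end{equation}
\end{lemma}

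\begin{proof}
The space $M^\perp$ has signature $(2,*)$. Let $\mathcal D$ be the component of its period domain containing $H(X)$. Let $\Gamma_M$ be the subgroup of $\Gamma$ fixing $M$ pointwise and preserving $\mathcal D$. It is arithmetic by Theorem~\ref{thm:torelli}.

Embed $X$ in a product of two projective spaces by $A$ and a high multiple of $L$. By Theorem~\ref{thm:syz}, this embedding extends to all small deformations with period in $\mathcal D$. So a smooth irreducible locally closed subset $T$ of the Hilbert scheme parametrizes such deformations, and the image of its period map in $\Gamma_M\backslash\mathcal D$ has nonempty interior. This map is algebraic by Borel's theorem \cite{Borel72}, hence dominant.

The subspace $W'$ defines a boundary stratum of the Baily--Borel compactification. Choose an irreducible curve through a point of this stratum whose general point is in the image of $T$. Lift it to $T$, complete it, and perform semistable reduction. The limit point of a period map lies in the stratum of the lowest nonzero term of the monodromy weight filtration. After changing the marking by $\Gamma_M$, this filtration is therefore $W'\subset W'^\perp\subset M^\perp$. The weights are $0,2,4$ if $j=1$, and $1,2,3$ if $j=2$. Schmid's norm estimate \cite[Theorem 6.6]{Schmid} bounds $\|v\|^2$ by a multiple of $m^{l-2}$ for $v$ of weight at most $l$. This is \eqref{eq:schmid}.

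It remains to prove $k\ge1$. Take $0\ne v\in W'$. It is monodromy invariant, so $h(\tau)=\int_{X_\tau}\Omega_\tau\cup v^n$ is holomorphic on the punctured disc. Write $\Omega_\tau=\sigma^n$. The Fujiki relation shows that $h$ is a constant multiple of $q(\sigma,v)^n$, and that $\int|\Omega_\tau|^2$ is a constant multiple of $q(\sigma,\bar\sigma)^n$. Since $\|v\|^2=4|q(\sigma,v)|^2/q(\sigma,\bar\sigma)$, we obtain
\[
|h|^2\asymp\|v\|^{2n}m^k.
\]
If $k=0$, then $h\to0$, so $\|v\|^n\lesssim|\tau|$. But pairing $v$ with a fixed $f\in M^\perp$ such that $q(v,f)=1$ gives $\|v\|\gtrsim s$. This is a contradiction.
\end{proof}

\section{The diameter formula}\label{sec:formula}

Fix a frame and put
\[
G(y)=y_1\cdots y_r\,F(P(y)),\qquad y\in(0,1]^r.
\]
By Proposition~\ref{prop:lipschitz}(ii) and Lemma~\ref{lem:reduction}(a), whenever $y_i'\le y_i$ for all $i$,
\begin{equation}\label{eq:G}
G(y)\prod_i(y_i'/y_i)^2\ \lesssim\ G(y')\ \lesssim\ G(y).
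\end{equation}
In particular $G\lesssim1$. Constants in this section may depend on the frame.

\begin{lemma}\label{lem:ranktwo}
If $r\le2$, then $G\asymp1$. If $r=3$, then $y_3^2\lesssim G(y)\lesssim1$.
\end{lemma}

\begin{proof}
There is nothing to prove if $r=0$. Otherwise put $j=\min(r,2)$ and $W'=\langle e_1,\dots,e_j\rangle$. As $j\le2$, there is a primitive $L\in\Lambda$ orthogonal to $W'$ with $q(L)>0$. A very general period orthogonal to $L$ gives $X\in\fM$ with $\Pic X=\Z L$. After a change of sign, $L$ is ample.

Apply Lemma~\ref{lem:family} with $A=0$. By Lemma~\ref{lem:reduction}(c), the planes $P(X_\tau,L)$ stay at bounded distance from $P(s,\dots,s,1,\dots,1)$, where $s=m^{-1/j}$ is repeated $j$ times. Theorem~\ref{thm:LT} gives $F\asymp m=s^{-j}$ at these planes. That is,
\[
G(s,\dots,s,1,\dots,1)\asymp1
\]
for all small $s$. The second inequality in \eqref{eq:G} now gives $G\gtrsim1$ if $r\le2$, and $G(y_1,y_2,1)\gtrsim1$ if $r=3$. In the latter case the first inequality gives $G(y)\gtrsim y_3^2$.
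\end{proof}

\begin{lemma}\label{lem:rankthree}
If $r=3$, then either $G(y)\asymp1$ on the whole region $y_1\le y_2\le y_3\le1$, or $G(y)\asymp y_3^2$ on this whole region.
\end{lemma}

\begin{proof}
Let $W=\langle e_1,e_2,e_3\rangle$ and choose a primitive $e\in W\cap\Lambda$. A very general period orthogonal to $e$ gives a manifold with Picard group $\Z e$. After a change of sign $e$ is nef, by Theorem~\ref{thm:torelli}(3). Let $A$ be the multiple of $e$ from Theorem~\ref{thm:syz}.

Choose a rational class $L$ close to a K\"ahler class, and project the period orthogonally to $\langle e,L\rangle^\perp$. This gives a small deformation $X$ on which $A$ is globally generated and $L$ is K\"ahler. We rescale $L$ to be integral. Then $q(A,L)>0$, so $W'=W\cap L^\perp$ is a plane in $M^\perp$, where $M=\langle A,L\rangle$. Moreover,
\[
W=\Q A\oplus W',\qquad W^\perp=\Q A\oplus(W'^\perp\cap M^\perp).
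\]

Take the family of Lemma~\ref{lem:family}, and put $s=m^{-1/2}$, $\beta_\tau=A+L/m$ and $P_\tau=P(X_\tau,\beta_\tau)$. Then $q(\beta_\tau)\asymp s^2$. For $v\in M$ one has $\|v\|_{P_\tau}^2=2q(v,\beta_\tau)^2/q(\beta_\tau)-q(v)$, so
\[
\|A\|_{P_\tau}\asymp s,\qquad\|L\|_{P_\tau}\asymp s^{-1}.
\]
Together with \eqref{eq:schmid} and Lemma~\ref{lem:reduction}(c), this shows that $P_\tau$ stays at bounded distance from $P(s,s,s)$. Therefore
\[
G(s,s,s)\asymp s^3\,\frac{D(\beta_\tau)^2}{\sqrt{q(\beta_\tau)}}\asymp\frac{D(\beta_\tau)^2}{m}.
\]

In case (a) of Proposition~\ref{prop:dichotomy} we get $G(s,s,s)\gtrsim1$ for all small $s$, and \eqref{eq:G} gives $G\asymp1$. In case (b) we get $G(s,s,s)\lesssim s^2$, so $G(y)\lesssim G(y_3,y_3,y_3)\lesssim y_3^2$. The reverse inequality is Lemma~\ref{lem:ranktwo}.
\end{proof}

Every three-dimensional isotropic subspace $W\subset\Lambda_\Q$ is the span of the $e_i$ of some frame. We define $\eps(W)=+1$ in the first case of Lemma~\ref{lem:rankthree}, and $\eps(W)=-1$ in the second. By Lemma~\ref{lem:reduction}(c), two frames with the same $W$ give rays $P(s,s,s)$ at bounded distance. So $\eps(W)$ depends only on $W$. It is $\Gamma$-invariant because $F$ is.

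\begin{proof}[Proof of Theorem~\ref{thm:diameter}]
By Proposition~\ref{prop:lipschitz}(i) it suffices to estimate $F(P)$. By Lemma~\ref{lem:reduction}(b) and $\Gamma$-invariance, we may assume $\rho(P,P(y))\le R$ for one of finitely many frames and some $y_1\le\dots\le y_r$. Then $F(P)\asymp F(P(y))$ and $x_i(P)\asymp y_i$.

If $r\le2$, Lemma~\ref{lem:ranktwo} gives $F(P)\asymp(x_1x_2)^{-1}$. If $r=3$, Lemma~\ref{lem:rankthree} gives $F(P)\asymp(x_1x_2x_3^{\eps(W)})^{-1}$ with $W=\langle e_1,e_2,e_3\rangle$. When $y_3$ is below a fixed constant, fixed integral multiples of $e_1,e_2,e_3$ have norm less than $1$, so $W(P)=W$. Otherwise $x_3\asymp1$ and the choice of sign only affects the constant.
\end{proof}

The proof of Lemma~\ref{lem:rankthree} applies to any family with the properties used there, and so it gives a criterion for the sign.

\begin{corollary}\label{cor:criterion}
Consider a hyperk\"ahler family as in Subsection~\ref{subsec:charts}, with $L$ ample and $A\ne0$ isotropic and globally generated. Suppose that the lowest term of the monodromy weight filtration is a plane $W'$, and put $W=\Q A\oplus W'$. For any essential valuation $\nu$, one has $\eps(W)=-1$ if and only if $\nu(K^*)\subset\Q$.
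\end{corollary}

\section{Classification of rigid classes}\label{sec:rigid}

Let $\alpha\ne0$ be nef and isotropic, let $\kappa$ be K\"ahler, and put $P_t=P(X,\alpha+t\kappa)$ for $0<t\le1$. Write $x_i=x_i(P_t)$. Since $q(\alpha+t\kappa)\asymp t$, Theorem~\ref{thm:diameter} becomes
\begin{equation}\label{eq:ray}
D(\alpha+t\kappa)^2\asymp\frac{\sqrt t}{x_1x_2x_3^{\eps}}.
\end{equation}

For a subspace $W\subset\Lambda_\Q$, let $c_t(W)$ be the covolume of $W\cap\Lambda$ in the norm of $P_t$, with $c_t(0)=1$. Minkowski's second theorem gives
\begin{equation}\label{eq:minkowski}
c_t(W(P_t))\asymp x_1x_2x_3,\qquad c_t(W)\gtrsim x_1\cdots x_j\quad(\dim W=j\le3).
\end{equation}
The next lemma extends \cite[Lemma 5.3]{FO} from isotropic vectors to isotropic subspaces.

\begin{lemma}\label{lem:arithmetic}
\begin{enumerate}[label=\textup{(\alph*)}]
\item One has $c_t(W)\gtrsim\sqrt t$, uniformly over isotropic $W$. If $W$ is isotropic and $\alpha\in W_\R$, then $c_t(W)\asymp\sqrt t$.
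\item If $W_i$ are isotropic, $t_i\to0$ and $c_{t_i}(W_i)\lesssim\sqrt{t_i}$, then $V_\alpha\subset W_i$ for all large $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\alpha'$ span the second isotropic line in $\langle\alpha,\kappa\rangle$, and put $E=\langle\alpha,\kappa\rangle^\perp$. The decomposition $\Lambda_\R=\R\alpha\oplus E\oplus\R\alpha'$ is orthogonal for the norm of $P_t$. The vectors $\alpha$ and $\alpha'$ have norms comparable to $t^{1/2}$ and $t^{-1/2}$, and the norm on $E$ is independent of $t$.

Let $\xi\in\bigwedge^j\Lambda$ be the exterior product of a basis of $W\cap\Lambda$. Write $\xi=\xi_-+\xi_0+\xi_+$, with
\[
\xi_-\in\alpha\wedge\textstyle\bigwedge^{j-1}E,\qquad \xi_0\in\bigwedge^jE\oplus\big(\alpha\wedge\alpha'\wedge\bigwedge^{j-2}E\big),\qquad \xi_+\in\alpha'\wedge\bigwedge^{j-1}E.
\]
For a fixed norm $|\cdot|$,
\[
c_t(W)\asymp t^{1/2}|\xi_-|+|\xi_0|+t^{-1/2}|\xi_+|\ \gtrsim\ t^{1/2}|\xi|.
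\]
As $\xi$ is a nonzero lattice vector, the first claim of (a) follows. If $\alpha\in W_\R$ and $W$ is isotropic, then $W_\R\subset\alpha^\perp=\R\alpha\oplus E$. Hence $\xi=\xi_-$, which proves the second claim.

In (b), the vectors $\xi$ of the $W_i$ are bounded, so only finitely many subspaces occur. One that occurs infinitely often has $\xi_0=\xi_+=0$. Then $\alpha\wedge\xi=0$, so its real span contains $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
The last sentence of the theorem is Corollary~\ref{cor:collapse}. So we must decide when \eqref{eq:ray} stays bounded below.

Suppose that $\alpha$ is nonrigid. Since $x_3\le x_3^\eps$, \eqref{eq:ray} and \eqref{eq:minkowski} give $c_t(W(P_t))\lesssim\sqrt t$. By Lemma~\ref{lem:arithmetic}(b), $V_\alpha\subset W(P_t)$ for small $t$. Thus $V_\alpha$ is isotropic.

Now assume that $V_\alpha$ is isotropic, of dimension $j$. By \eqref{eq:minkowski} and Lemma~\ref{lem:arithmetic}(a),
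\[
x_1\cdots x_j\lesssim c_t(V_\alpha)\asymp\sqrt t\lesssim c_t(W(P_t))\asymp x_1x_2x_3.
\]
Hence $x_1x_2x_3\asymp\sqrt t$, and $x_3\asymp1$ if $j\le2$. In that case \eqref{eq:ray} gives $D(\alpha+t\kappa)\asymp1$, and $\alpha$ is nonrigid.

If $j=3$, Lemma~\ref{lem:arithmetic}(b) shows that $W(P_t)=V_\alpha$ for small $t$. Therefore
\[
D(\alpha+t\kappa)^2\asymp x_3^{1-\eps(V_\alpha)}.
\]
It remains to see that $x_3\to0$. Otherwise $x_1x_2\lesssim\sqrt t$ along a sequence $t\to0$. Lattice vectors realizing the first two minima then span an isotropic plane of covolume $\lesssim\sqrt t$. By Lemma~\ref{lem:arithmetic}(b) this plane would contain $V_\alpha$, which is impossible.
\end{proof}

\begin{remark}\label{rem:syz}
Theorem~\ref{thm:syz} is needed only for Lemma~\ref{lem:rankthree} and the resulting criterion for the sign. Without it, define $\eps(W)=+1$ if $\inf G>0$, and $\eps(W)=-1$ otherwise. In the second case \eqref{eq:G} shows that $G(y)\to0$ as $\max y_i\to0$. This fact and Lemma~\ref{lem:ranktwo} suffice for the proof of Theorem~\ref{thm:rigid}.
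\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:algebraic}]
The space $H^{1,1}(X,\R)$ is Lorentzian, so it meets each isotropic subspace in at most a line. This gives countability. If $\alpha\in\NS(X)_\R$, then $V_\alpha\subset\NS(X)_\Q$, and $V_\alpha$ can be isotropic only if it is a line. So an irrational $\alpha$ is rigid.

For ample $\beta$, the Hodge norm on $\NS(X)^\perp$ is independent of $\beta$, and the projection of $\Lambda$ to this space is discrete. Hence there is $\eta\in(0,1)$, depending only on $X$, such that lattice vectors of norm less than $\eta$ lie in $\NS(X)$. They span an isotropic subspace of $\NS(X)_\Q$, so at most a line. Thus $x_2,x_3\ge\eta$. An isotropic $e\in\NS(X)$ has norm $\sqrt2\,|q(e,\beta)|/\sqrt{q(\beta)}$, and the formula follows from Theorem~\ref{thm:diameter}.
\end{proof}

\section{Examples: computing the signs}\label{sec:signs}

\subsection{Kummer surfaces and Hilbert schemes}

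\begin{proof}[Proof of Theorem~\ref{thm:signs}\textup{(a)} and \textup{(c)}]
A primitive isotropic sublattice of rank three in $\Kthree$ gives a splitting $U^{\oplus3}\oplus(W^\perp/W)$. So there are two monodromy orbits of subspaces $W$, one for each even unimodular negative definite lattice of rank $16$.

Give the tori of Section~\ref{sec:torus} parallel complex structures. Let $X$ be the associated Kummer surfaces, and let $\beta$ be the nef and big class induced by the flat K\"ahler form. Lemma~\ref{lem:monotone} and Propositions~\ref{prop:dD} and~\ref{prop:lipschitz} give $F(H(X)\oplus\R\beta)\asymp d(X,\beta)$, since $q(\beta)$ is constant.

Positive currents in $\beta$ induce positive currents on the torus, so $d(X,\beta)\lesssim\ell_1^2$ by Proposition~\ref{prop:dD}. A small fixed multiple of $\ell_1^2\cos(2\pi\theta_1)$ is an even function that is plurisubharmonic with respect to the flat form. It descends to $X$ and gives $d(X,\beta)\gtrsim\ell_1^2$. By Lemma~\ref{lem:reduction}(c), the two families of Section~\ref{sec:torus} show that $\eps(W_\pm)=\pm1$.

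To identify the orbit of $W_+$, consider a two-torus through four two-torsion points which lies in $\{\theta_1=0\}$ or $\{\theta_1=\frac12\}$. It gives a class in $\Kthree\cap W_+^\perp$ which is congruent modulo $W_+$ to minus half the sum of the four exceptional curves. For each of the two sets of eight exceptional curves, the curves and these half sums generate $E_8(-1)$. So $W_+^\perp/W_+\cong E_8(-1)^{\oplus2}$, and $W_-$ lies in the other orbit.

Next, given $W\subset\Kthree\otimes\Q$, choose $\alpha$ with $V_\alpha=W$. A very general period orthogonal to $\alpha$ gives a K3 surface $S$ with $\Pic S=0$, on which $\pm\alpha$ is nef. The induced nef class on $S^{[n]}$ is rigid if and only if $\alpha$ is. Indeed, distinct currents on $S$ give distinct symmetric currents on $S^n$, and hence on $S^{[n]}$. Conversely, if $\alpha$ is rigid, then so is $\sum p_i^*\alpha$, by Corollary~\ref{cor:collapse} applied to the product metrics. By Theorem~\ref{thm:rigid}, the sign of $W$ is unchanged. This proves (a).

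For (c), choose $W$ with $\eps(W)=+1$. By dimension, $W_\R\cap H(X)^\perp$ contains a class $\alpha\ne0$. Since $\Pic X=0$, this class is irrational and nef up to sign. It is nonrigid by Theorem~\ref{thm:rigid}.
\end{proof}

\subsection{All cusps of \texorpdfstring{$K3^{[n]}$}{K3[n]}-type}

Let $n\ge2$ and $\Lambda=\Kthree\oplus\Z\delta$, with $q(\delta)=2-2n$. Fix a primitive $C\in\Kthree$ with $q(C)=2n-2$.

The discriminant group of $\Lambda$ is cyclic. So each three-dimensional isotropic $W$ contains a vector $e\in\Lambda$ with $q(e,\Lambda)=\Z$. By Eichler's criterion and the description of $\Gamma$ in \cite[\S9]{Markman}, we may assume $e=C-\delta$. Then $W=\Q e\oplus W'$, where $W'=W\cap\delta^\perp$ is an isotropic plane in $C^\perp\subset\Kthree\otimes\Q$. The lattice $W^\perp/W$ equals $W'^\perp/W'$, the latter computed in $C^\perp$.

Let $(S_\tau,C)$ be a type~II degeneration of polarized K3 surfaces with lowest weight space $W'$, whose very general fiber has Picard group $\Z C$. Such a family is obtained as in Lemma~\ref{lem:family}, by taking the curve through a very general point.

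\begin{proposition}\label{prop:hilb}
Let $\nu$ be an essential valuation of the family $S_\tau$. Then $\eps(W)=-1$ if and only if $\nu(\phi/\phi')\in\Q$ for all nonzero sections $\phi,\phi'$ of $C$ on the generic fiber.
\end{proposition}

\begin{proof}
The valuation $\nu$ is monomial along a double curve $E$, in coordinates with $zz'=\tau$. Put $w=\nu(z)\notin\Q$. By Gaussian elimination over $\C(\cC)$, there is a basis $\phi_0,\dots,\phi_n$ of sections whose leading terms, in a local trivialization, are $c_i(\zeta)z^{a_i}$, where $a_i\in\Z$ and the $c_i$ with a common exponent are linearly independent. The elimination ends because $\nu$ extends to the generic fiber over $\C((\tau))$. The condition in the proposition says that all $a_i$ are equal.

Let $X_\tau$ be the compactified Jacobian of degree $n$ of the linear system $|C|$. For small $\tau\ne0$ it is a projective hyperk\"ahler manifold birational to $S_\tau^{[n]}$. The class $A=C-\delta$ defines its support map to $|C|\cong\PP^n$. On $S_\tau^n$ this map sends $n$ points to the member of $|C|$ through them. So the field $K$ is generated by the ratios of the maximal minors of $(\phi_i(p_j))$.

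Choose $w_1,\dots,w_n$ close to $w$, with $1,w_1,\dots,w_n$ independent over $\Q$. These weights define a monomial valuation along $E^n$ in the $n$-fold fiber product. It induces an essential valuation $\tilde\nu$ of the family $X_\tau$, because the essential skeleton of $S_\tau^{[n]}$ is the symmetric power of that of $S_\tau$ \cite{BrownMazzon}.

Suppose that all $a_i$ are equal. The residues of the ratios of minors then define the map that sends $n$ points of the curve $(c_0:\dots:c_n)$ to the hyperplane through them. This curve spans $\PP^n$, so the map is dominant. The residue field of $K$ thus has transcendence degree $n$, and Abhyankar's inequality forces $\tilde\nu(K^*)\subset\Q$.

Otherwise, consider the minor that omits $\phi_i$. Its leading monomial matches the exponents $a_l$, $l\ne i$, with the weights $w_j$ in opposite order. The coefficient of this monomial is a product of determinants of linearly independent functions evaluated at independent points, so it is nonzero. The monomial has total degree $\sum_{l\ne i}a_l$ in $z_1,\dots,z_n$. Two minors with $a_i\ne a_{i'}$ therefore have a ratio of irrational value. Corollary~\ref{cor:criterion} finishes the proof.
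\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:signs}\textup{(b)}]
The moduli space of K3 surfaces of degree two has four boundary curves, distinguished by the four root systems in the statement \cite{Friedman,Laza}. The case $2E_8+A_1$ follows from part (a). The cases $E_7+D_{10}$, $D_{16}+A_1$ and $A_{17}$ are realized by the double planes
\[
u^2=f^2g+\tau h,
\]
where $f$ is a general form of degree $1$, $2$ and $3$ respectively, $g$ is general of degree $6-2\deg f$, and $h$ is a very general sextic \cite{Laza}.

The sections of $C$ are the linear forms. The double curve lies over $\{f=0\}$, and its two branches are $u\pm f\sqrt g=0$. A monomial valuation with irrational weights $w_0,w_1$ along these branches is essential, and it gives $f$ the irrational value $\min(w_0,w_1)$. Forms that are not divisible by $f$ have value zero.

If $f$ is linear, its ratio with another linear form has irrational value, so $\eps(W)=+1$. If $\deg f\ge2$, take any nonzero linear form with coefficients in $\C(\cC)$ and scale it by a power of $\tau$ to have nonzero reduction. It then has value zero, so $\eps(W)=-1$.
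\end{proof}

\end{document}
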